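\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Exc}{Exc}

\begin{document}

\title[When the Green--Griffiths locus is everything]{The Green--Griffiths locus fills a manifold for at most two reasons}
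\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for the Green--Griffiths locus of a projective directed manifold to be the whole manifold, extending the sufficient condition of Diverio and Rousseau. We deduce that the Green--Griffiths locus of a surface of general type is either the exceptional set or the whole surface, and that the second case is always caused by a foliation by curves on a dominating variety. We also compute the base locus of jet differentials of each order on compact quotients of bounded symmetric domains.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a connected complex projective manifold, $V\subset T_X$ is a nonzero holomorphic subbundle, and $A\to X$ is a very ample line bundle. We write $E^{GG}_{k,m}V^*$ for the bundle of jet differentials of order $k$ and weight $m$, and we call a global section of $E^{GG}_{k,m}V^*\otimes A^{-1}$ a \emph{negative} jet differential. These sections constrain entire curves.

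\begin{theorem}[\cite{GG80,SY97,Dem97}]\label{fund}
Every negative jet differential vanishes along every entire curve tangent to $V$.
\end{theorem}

Let $\pi\colon J\to X$ be the space of formal arcs tangent to $V$, and let $B\subset J$ be the common zero set of the negative jet differentials. It does not depend on $A$. An arc $f$ is \emph{regular} if $f'(0)\ne0$.

\begin{definition}
The \emph{Green--Griffiths locus} $GG(X,V)$ is the Zariski closure of the set of origins of the regular arcs in $B$. The \emph{exceptional set} $\Exc(X,V)$ is the smallest Zariski closed set containing the nonconstant entire curves tangent to $V$. We omit $V$ when $V=T_X$.
\end{definition}

This is the locus of \cite{DR15}, read with regular jets as in \cite{Dem15}. (Otherwise the jets $t\mapsto t^kv$ would make it equal to $X$ whenever there is no negative symmetric differential.) Theorem \ref{fund} gives $\Exc(X,V)\subset GG(X,V)$.

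Lang asked whether equality holds, and reported a counterexample of Green \cite{Lan86}. Diverio and Rousseau \cite{DR15} explained it by a criterion: if a nonzero saturated subsheaf $\mathcal W\subset V$ satisfies
\begin{equation}\label{DR}
H^0\bigl(X,(\mathcal W^*)^{[m]}\otimes A^{-1}\bigr)=0\quad\text{for all }m\ge1,
\end{equation}
then $GG(X,V)=X$. They deduced that $GG(X)=X$ for products and for compact quotients of bounded symmetric domains of rank at least two. In the opposite direction, Demailly \cite{Dem15} obtains the degeneracy of entire curves from jet differentials which live only on subvarieties of the jet spaces. As he points out, this gives no information on $GG(X,V)$. Guo, Hou and Xie \cite{GHX26} have recently proved that on a surface $S$ of general type $\Exc(S)$ is a finite union of rational and elliptic curves. This does not determine $GG(S)$.

We give a condition which is necessary as well as sufficient. It involves two notions. The first extends (\ref{DR}) to differential equations of any order.

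\begin{definition}
A \emph{system} is an irreducible closed subset $Z\subset J$ which contains a nonconstant arc, is invariant under reparametrization, and whose ideal is stable under $d/dt$. It is \emph{dominant} if $\pi(Z)=X$, and \emph{null} if $H^0(Z,\pi^*A^{-1})=0$.
\end{definition}

The proof in \cite{DR15} shows that, under (\ref{DR}), the closure of the set of arcs tangent to $\mathcal W$ is a dominant null system. In general, a system is null exactly when the tautological bundle is not big on its image in any stage of the Demailly--Semple tower (Proposition \ref{semple}).

The second notion concerns rational curves. Let $K\supset\C$ be a complete non-archimedean field, with absolute value trivial on $\C$. Let $f=[F_0:\dots:F_N]$ be an analytic map from the closed unit disc over $K$ to $X\subset\mathbb P^N$, where the $F_i$ have no common zero, and put
$$
T(f)=\log\max_i\|F_i\|-\log\max_i|F_i(0)|.
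$$
For $K=\C((s))$, one should think of a family of discs with parameter $s$. Then $T(f)$ is a weighted degree of the rational curves which bubble off at $s=0$. We say that \emph{bubbling is bounded} by an effective divisor $R$ if
\begin{equation}\label{bub}
T(f)\le-\log|s_R(f(0))|
\end{equation}
for all $K$ and all such $f$ tangent to $V$, where $s_R$ is the canonical section of $\cO(R)$.

\begin{theorem}\label{main}
Let $(X,V)$ be a projective directed manifold. Then $GG(X,V)=X$ if and only if at least one of the following holds:
\begin{itemize}
\item[(a)] there is a dominant null system;
\item[(b)] no divisor bounds the bubbling.
\end{itemize}
Moreover, if bubbling is bounded by $R$, there are finitely many null systems such that a nonconstant arc with origin outside $R$ lies in $B$ if and only if it lies in one of them.
\end{theorem}

The last assertion is an analogue, on the space of arcs, of Nakamaye's theorem on nef line bundles \cite{Nak00}. We assume no positivity of $V^*$, and the tautological bundles need not be nef at any finite order. Case (b) can often be excluded.

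\begin{corollary}\label{norat}
Suppose that some big line bundle on $X$ has degree $\le0$ on every rational curve tangent to $V$. Then $GG(X,V)=X$ if and only if there is a dominant null system.
\end{corollary}

This applies if no rational curve is tangent to $V$. It also applies if $X$ has a generically finite morphism to a projective variety without rational curves, for instance if $X$ has maximal Albanese dimension.

For surfaces no such hypothesis is needed, and the criterion takes a form close to (\ref{DR}). Let $\cF$ be a foliation by curves on a projective manifold. Following Demailly \cite{Dem11}, we call a twisted section $\omega$ of $K_\cF^m$ \emph{bounded} if $|\omega(v^m)|\le C\|v\|^m$, in hermitian norms, for all vectors $v$ tangent to $\cF$ at its regular points.

\begin{theorem}\label{surfaces}
Let $S$ be a smooth projective surface of general type.
\begin{enumerate}
\item Either $GG(S)=S$ or $GG(S)=\Exc(S)$. If $GG(S)\neq S$, this set is the union of the finitely many rational and elliptic curves of $S$.
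\item One has $GG(S)=S$ if and only if there are a projective manifold $Y$, a surjective morphism $g\colon Y\to S$, and a foliation by curves $\cF$ on $Y$, not contracted by $g$, such that $K_\cF^m\otimes g^*A^{-1}$ has no nonzero bounded section, for any $m\geq1$, on any smooth modification of $Y$.
\item If $T_S^*$ is big, for instance if $c_1^2>c_2$, then $GG(S)=S$ if and only if $S$ is rationally dominated by a product of two curves or by a Hilbert modular surface.
\end{enumerate}
\end{theorem}

Here a Hilbert modular surface is a projective model of the quotient of the bidisc by an irreducible lattice, cocompact or not. Thus, for surfaces, Lang's equality fails only when $GG(S)$ is everything. With a big cotangent bundle, every failure comes from products or from examples of Green's type.

Finally, we sharpen the theorem of \cite{DR15} on locally symmetric manifolds by finding the whole base locus at each order.

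\begin{theorem}\label{bsd}
Let $X$ be a projective manifold uniformized by a bounded symmetric domain $\Omega\subset\C^n$, in its Harish-Chandra realization. Write a $k$-jet of $X$ as the image of $a_1t+\dots+a_kt^k$ under a covering map $\Omega\to X$. All negative jet differentials of order $k$ vanish at this jet if and only if there is a vector $b\ne0$ such that the bisectional curvature of the Bergman metric at $0$ vanishes on every pair $(a_j,b)$.
\end{theorem}

For the Siegel domain, the condition is that the symmetric matrices $a_j$ have a common nonzero kernel vector. The case $k=1$ goes back to Mok \cite{Mok89}; see \cite{Rap26} for recent related work on differential forms. For irreducible $\Omega$ of rank at least two, the argument of \cite{DR15} places the jets of minimal discs in the base locus.

We have not decided whether (b) can occur without (a). This and two other open points are discussed in Section \ref{final}.

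\section{Proof of Theorem \ref{main}}

We have $J=\operatorname{Spec}_X\cE$, where $\cE=\bigoplus_{m\ge0}\cE_m$ is the sheaf of jet differentials of all orders, graded by weight. It is a sheaf of domains with a derivation $D=d/dt$. The value of a local section $P$ along an arc $f$ is the series
$$
P(f)(t)=\sum_j (D^jP)(f)\,t^j/j!.
$$
Closed subsets $Z\subset J$ are taken reduced, and we regard $\cO_Z=\cE/I_Z$ as a sheaf on $X$. Products of subsheaves are taken inside $\cE$ or $\cO_Z$.

Let $x_0,\dots,x_N$ be a basis of $H^0(X,A)$ and $U_i=\{x_i\ne0\}$. The $\C$-algebra $\cE(U_i)$ is generated by the $D^j(x_p/x_i)$. Being countably generated, it satisfies the Nullstellensatz. By the Ritt--Raudenbush theorem \cite{Kap57}, a closed set with $D$-stable ideal has finitely many irreducible components, and their ideals are $D$-stable. If the set is invariant under reparametrization, so are its components. If $Z$ is a system, then $\pi(Z)$ is closed because $Z$ is a cone. By $D$-stability, $\dim\pi(Z)>0$ and regular arcs are dense in $Z$.

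\subsection{Non-archimedean discs}

A \emph{valued field} will be a complete algebraically closed non-archimedean field $K\supset\C$, trivially valued on $\C$, with $|K^*|=\mathbb R_{>0}$. Every field with a real valuation trivial on $\C$ embeds in one. We write $K^\circ$ for the valuation ring.

The origin of an arc $f\in J(K)$ extends to $\operatorname{Spec}K^\circ\to X$. The image of the closed point is the \emph{centre} of $f$. The norm $|P|(f)$ of a twisted jet differential is computed in any frame at the centre. For a coherent subsheaf $\cM\subset\cO_Z$ and $f\in Z(K)$, we let $|\cM|(f)$ be the largest norm of a set of generators at the centre. Then $|\cM\cM'|=|\cM||\cM'|$. Inequalities between norms are meant over all valued fields.

Suppose that $f=[F_0:\dots:F_N]$, with $F_i$ convergent and without common zero on $|t|\le r$. We put $T_f(r)=\log\|F\|_r-\log\|F(0)\|$, where $\|\cdot\|_r$ is the Gauss norm and norms of vectors are maxima. If there is no such expression, we put $T_f(r)=+\infty$. Let
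$$
T(f)=\sup_{r<1}T_f(r),
$$
and call $f$ a \emph{disc} if $T(f)<\infty$. This extends the notation of the introduction. If bubbling is bounded by $R$, then (\ref{bub}) holds for all discs.

\begin{lemma}\label{schwarz}
Let $Z\subset J$ be closed with $D$-stable ideal, $a\in\mathbb Z$, and $Q\in H^0(X,\cO_Z\otimes A^a)$. Then $|Q|(f)\le e^{aT(f)}$ for every disc $f$ in $Z$.
\end{lemma}

\begin{proof}
Fix $r<1$ and $F$ as above. Write $Q/x_i^a$ as a polynomial in the $D^j(x_p/x_i)$, with complex coefficients and of weight at most $m$. For $F_i\not\equiv0$, substituting $f$ gives a meromorphic function $q_i$ whose poles are zeros of $F_i$. Since $I_Z$ is $D$-stable, its elements vanish identically along $f$. So $q=F_i^aq_i$ does not depend on $i$, and it is analytic on $|t|\le r$.

Choose $i$ with $\|F_i\|_r=\|F\|_r$. Every meromorphic function $u$ satisfies $\|u'\|_r\le\|u\|_r/r$, so $\|q_i\|_r\le r^{-m}$. Hence
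$$
\|F(0)\|^a\,|Q|(f)=|q(0)|\le\|q\|_r\le r^{-m}\|F\|_r^a.
$$
Now let $r\to1$.
\end{proof}

Next we compute $T$ by means of global jet differentials. For $l\ge1$, choose $l$ of the series $t^ax_i(f(t))$ with $0\le a<l$, written in a local frame of $A$. Take the determinant of their coefficients of $1,t,\dots,t^{l-1}$. Multiplying all the series by a unit $u(t)$ multiplies it by $u(0)^l$. So these determinants are global sections of $\cE\otimes A^l$. Let $\cD_l\subset\cE$ be the coherent subsheaf they generate. Then $\cD_l\otimes A^l$ is globally generated. Put
$$
T_l(f)=\tfrac1l\log|\cD_l|(f).
$$
The idea of detecting meromorphic continuation by such determinants is due to Hadamard and Borel and, over non-archimedean fields, to Dwork \cite{Dwo60}. Wronskians play a related role in \cite{Bro17,Ret26}.

\begin{lemma}\label{height}
For every arc $f$, we have $0=T_1(f)\le T_2(f)\le\cdots$ and $\lim T_l(f)=T(f)$.
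\end{lemma}

\begin{proof}
Let $y_i=x_i(f(t))$ in a frame at the centre, so that $\max|y_i(0)|=1$. Let $\Lambda=\sum K^\circ[t]\,y_i$. Its image in $K[t]/t^l$ is a lattice, and $|\cD_l|(f)$ is the norm of the determinant of a basis. A triangular basis gives
$$
|\cD_l|(f)=\tau_0\cdots\tau_{l-1},\qquad \tau_j=\max\{|c| : ct^j+O(t^{j+1})\in\Lambda\}.
$$
As $t\Lambda\subset\Lambda$, we have $1=\tau_0\le\tau_1\le\cdots$. Thus $T_l(f)$ increases to $\log\tau$, where $\tau=\sup\tau_j$.

Suppose that $f$ is a disc. For $r<1$, compute the determinants with $F$ normalized by $\|F(0)\|=1$. The entries have norm at most $r^{-l}e^{T(f)}$. Letting $r\to1$ gives $T_l(f)\le T(f)$.

Conversely, suppose that $\tau<\infty$ and fix $r<1$. Choose $g=ct^j+\cdots\in\Lambda$ with $|c|\ge r\tau$, and write $F_i=t^jy_i/g=\sum b_nt^n$. Then
$$
t^jy_i-(b_0+\dots+b_{n-1}t^{n-1})\,g=cb_nt^{j+n}+\cdots.
$$
After division by a scalar of norm $\max(1,|b_0|,\dots,|b_{n-1}|)$, the left side lies in $\Lambda$. By induction, $|b_n|\le r^{-n-1}$. So for $r'<r$ the $F_i$ converge on $|t|\le r'$, with $\|F\|_{r'}\le1/r$ and $\|F(0)\|=1/|c|\ge1/\tau$. Removing a common factor does not increase $\|F\|_{r'}/\|F(0)\|$. Hence $T_f(r')\le\log(\tau/r)$, and $T(f)\le\log\tau$.
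\end{proof}

\begin{proposition}\label{key}
Let $Z\subset J$ be closed, and let $\cM\subset\cO_Z$ be coherent with $|\cM|\le1$ on all discs in $Z$. For every $n\ge1$ there is an $l\geq1$ such that $|\cM|^{nl}\le|\cD_l|$ on all arcs in $Z$.
\end{proposition}

\begin{proof}
Otherwise there are arcs $f_l$ in $Z$ with $n\log|\cM|(f_l)>T_l(f_l)\ge0$. Raising each absolute value to a suitable power, we arrange that $\log|\cM|(f_l)=1$. Then $T_j(f_l)\le n$ for $j\le l$. Fix a nonprincipal ultrafilter. We may assume that the centres lie in $U_0$ along it.

The function $D^j(x_i/x_0)/j!$ is the determinant attached to the series $x_0,tx_0,\dots,t^{j-1}x_0,x_i$ in the frame $x_0$. Its norm at $f_l$ is therefore at most $e^{(j+1)n}$ for $l>j$. It follows that $P\mapsto\lim_l|P|(f_l)$ is a finite multiplicative seminorm on $\cE(U_0)$. It vanishes on $I_Z$ and is at most $1$ on $\cO_X(U_0)$.

This seminorm defines an arc $f$ in $Z$, centred in $U_0$, with $T_j(f)\le n$ for all $j$ and $\log|\cM|(f)=1$. By Lemma \ref{height}, $f$ is a disc, which contradicts the hypothesis.
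\end{proof}

\subsection{The base locus when bubbling is bounded}

Call a coherent sheaf on $X$ \emph{positive} if its twist by $A^{-1}$ is globally generated. Thus $I_B$ is the radical of the ideal generated by the positive subsheaves of $\cE$. The next lemma is our source of new global sections.

\begin{lemma}\label{extension}
Let $\cK\subset\cQ$ and $\cS$ be coherent subsheaves of $\cE$. Suppose that $\cS$ and $\cQ/\cK$ are positive, and that $|\cK|^q\le|\cS|$ on all arcs, for some $q\ge1$. Then $\cQ\subset I_B$.
\end{lemma}

\begin{proof}
We may assume $\cQ\ne0$. Put $\cN=\cQ^q+\cS$, and consider
$$
p\colon Y=\operatorname{Proj}_X\bigoplus_{j\ge0}\cN^j\to X,\qquad L=\cO_Y(1).
$$
This is a projective variety whose function field lies in $\C(J)$. We claim that $L\otimes p^*A^{-1}$ has degree $\ge0$ on every irreducible curve $C\subset Y$. This is clear if $p^*\cS\to L$ is nonzero on $C$, since $\cS$ is positive.

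Otherwise, let $y\in C$. Choose a real valuation centred at $y$ and extend it to $\C(J)$. For the resulting arc, a local section of $\cN$ vanishes at $y$, as a section of $L$, exactly when its norm is less than $|\cN|$. Since
$$
|\cK\cQ^{q-1}|^q\le|\cS|\,|\cN|^{q-1}<|\cN|^q,
$$
the sheaf $\cK\cQ^{q-1}$ vanishes at $y$, hence on all of $C$. So $L|_C$ is a quotient of the pull-back of $\operatorname{Sym}^q(\cQ/\cK)$, which is positive. This proves the claim.

As $L$ is $p$-ample, the bundle $L^{e+1}=(L\otimes p^*A^e)\otimes(L\otimes p^*A^{-1})^e$ is ample for large $e$. By Serre vanishing and Castelnuovo--Mumford regularity, $\cN^j=p_*L^j$ is positive for large $j$. Hence $\cQ^{qj}\subset I_B$.
\end{proof}

In the rest of this subsection, bubbling is bounded by $R$. Put $\Sigma=\cO_X(-R)$, and fix $c\geq0$ such that $\Sigma\otimes A^c$ is globally generated. Let $B^\circ$ be the closure of $B\setminus\pi^{-1}(R)$, with ideal $I^\circ$. Then $\Sigma I^\circ\subset I_B$.

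Call a coherent subsheaf $\cM\subset\cE$ \emph{disc-bounded} if $|\cM|\le1$ on all discs. Sums and products of such sheaves are disc-bounded. Lemma \ref{schwarz} and (\ref{bub}) show that, for $b\geq0$,
\begin{equation}\label{clear}
\Sigma^b\cM\text{ is disc-bounded if }\cM\otimes A^b\text{ is globally generated.}
\end{equation}

\begin{lemma}\label{glue}
If $\cQ\subset\cE$ is disc-bounded and its image in $\cO_{B^\circ}$ is positive, then this image is zero.
\end{lemma}

\begin{proof}
Replace $\cQ$ by $\cQ^{c+1}$ and put $\cK=\cQ\cap I^\circ$. Then $\Sigma\cQ/\Sigma\cK$ is positive. Since $\Sigma\cK\subset I_B$, we have $(\Sigma\cK)^e\subset\cP\cM$ for some $e\geq1$, some positive $\cP\subset\cE$ and some coherent $\cM\subset\cE$. By (\ref{clear}), $\cM'=\Sigma^b\cM\cK^b$ is disc-bounded for large $b$, and $(\Sigma\cK)^{e+b}\subset\cP\cM'$.

Proposition \ref{key} gives an $l$ with $|\cM'|^{2l}\le|\cD_l|$. Therefore
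$$
|\Sigma\cK|^{2l(e+b)}\le|\cP^{2l}\cD_l|
$$
on all arcs. The sheaf $\cP^{2l}\cD_l$ is positive. Lemma \ref{extension} gives $\Sigma\cQ\subset I_B$, so $\cQ\subset I^\circ$.
\end{proof}

\begin{proposition}\label{structure}
The ideal $I^\circ$ is $D$-stable, and $H^0(X,\cO_Z\otimes A^{-1})=0$ for every irreducible component $Z$ of $B^\circ$.
\end{proposition}

\begin{proof}
Let $P$ be a negative jet differential, given by $p$ in a local frame. We show by induction that $D^jp\in I^\circ$. Suppose this is known in orders less than $j$. By the Leibniz rule, the $D^jp$ glue to a section of $\cO_{B^\circ}\otimes A^{-1}$, and $D^j(x_iP)=x_iD^jp$ on $B^\circ$. The global functions $D^j(x_iP)$ generate a subsheaf of $\cE$ which is disc-bounded by Lemma \ref{schwarz}, and its image in $\cO_{B^\circ}$ is positive. Lemma \ref{glue} gives $D^jp\in I^\circ$.

Over $X\setminus R$, the ideal $I^\circ$ is thus the radical of a $D$-stable ideal, so it is $D$-stable. Membership in $I^\circ$ is tested over $X\setminus R$, and the first assertion follows. In particular, $B^\circ$ has finitely many components, none of which lies over $R$.

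Now suppose that a component $Z$ carries a nonzero section of $A^{-1}$. It generates a positive subsheaf $\cL\subset\cO_Z$, and $|\cL|\le1$ on discs by Lemma \ref{schwarz}. By Proposition \ref{key}, there is an $l$ such that the nonzero positive sheaf $\cL_1=(\Sigma\cL^{c+1})^l$ satisfies
$$
|\cL_1|\le|\Sigma^l\cD_l|\quad\text{on all arcs in }Z.
$$
Integrality over a finitely generated domain is tested by real valuations. Hence $\cL_1$ is integral over the image of $\cO_X[\Sigma^l\cD_l]$ in $\cO_Z$.

Let $\mathcal B\subset\cO_Z$ be the image of the union of all disc-bounded sheaves. It is an $\cO_X$-algebra, and it contains the image of $\Sigma^l\cD_l$ by (\ref{clear}). So $\mathcal B[\cL_1]$ is locally a finite $\mathcal B$-module. Applying (\ref{clear}) to its generators, we find a single $b$ such that
$$
\Sigma^b\cL_1^j\subset\mathcal B\quad\text{for all }j.
$$
Choose a disc-bounded $\cQ_j\subset\cE$ with image $\Sigma^b\cL_1^j$. By (\ref{clear}) again, there is a disc-bounded $\mathcal H$ which vanishes on the other components of $B^\circ$ but not on $Z$. The image of $\mathcal H\cQ_j$ in $\cO_{B^\circ}$ is isomorphic to its image $\mathcal H\Sigma^b\cL_1^j$ in $\cO_Z$. This is nonzero, and positive for large $j$, contrary to Lemma \ref{glue}.
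\end{proof}

\subsection{Bubbles}

We recall some potential theory on the Berkovich disc \cite{BR10,CL11}. Let $f=[F]$ be an analytic map from a closed disc to $X$. On a closed subdisc $\xi=\{|t-a|\le|\lambda|\}$, the map $\tau\mapsto f(a+\lambda\tau)$ reduces to a morphism $\bar f_\xi\colon\mathbb P^1\to X$ over the residue field. The finite points of this $\mathbb P^1$ correspond to the residue classes of $\xi$, that is, to its open subdiscs of radius $|\lambda|$.

We call $\xi$ a \emph{bubble} if $\bar f_\xi$ is nonconstant. There are finitely many bubbles. In the interior of the disc, the Laplacian of $\log\|F\|$ is supported on them, with masses $\deg\bar f_\xi^*A$.

For a line bundle $M$, let $d_M(\rho)$ be the sum of the $\deg\bar f_\xi^*M$ over the bubbles contained in $|t|\le\rho$. For an effective divisor $E\not\ni f(0)$, let $n_E(\rho)$ be the number of zeros of $s_E\circ f$ there. The Poisson--Jensen formula and the bound $|s_E|\le1$ give
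\begin{equation}\label{jensen}
T_f(r)=\int_0^rd_A(\rho)\frac{d\rho}\rho,\qquad
\int_0^r\bigl(n_E(\rho)-d_E(\rho)\bigr)\frac{d\rho}\rho\le-\log|s_E(f(0))|.
\end{equation}

\begin{proposition}\label{necessary}
If $GG(X,V)\ne X$, then bubbling is bounded by some divisor.
\end{proposition}

\begin{proof}
Let $s$ be a homogeneous polynomial of degree $c$ in the $x_i$ which vanishes on $GG(X,V)$ but not on $X$. By the Nullstellensatz, $(s\cE_1)^e\subset\cP\cE$ for some $e$, where $\cP$ is generated by finitely many homogeneous negative jet differentials.

Let $f=[F]$ be defined on the closed unit disc and tangent to $V$, with $\|F\|_1=1$ and $s(f(0))\ne0$. Consider on the Berkovich disc the function
$$
u=e\log|s\circ f|-\log\|F\|=e\log|s(F)|-(ec+1)\log\|F\|.
$$
It is subharmonic away from the bubbles, and $u\le0$ at the boundary point.

Let $\xi$ be a bubble of radius $|\lambda|$. For $a\in\xi$ outside finitely many residue classes, we have $u(a)=u(\xi)$, and the arc $g(t)=f(a+\lambda t)$ satisfies $T(g)=0$ and $|\cE_1|(g)=1$. Every local section of $\cE$ at the centre of $g$ has norm at most $1$ at $g$. Put $f_a(t)=f(a+t)$. By homogeneity and Lemma \ref{schwarz},
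$$
|s(f(a))|^e\le|\cP|(g)\le|\cP|(f_a)\le \exp(-T(f_a))=\|F(a)\|.
$$
So $u(\xi)\le0$. The maximum principle now gives $u(0)\le0$, that is, $T(f)\le-e\log|s(f(0))|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Every null system is contained in $B$, so (a) implies $GG(X,V)=X$. So does (b), by Proposition \ref{necessary}.

Suppose that bubbling is bounded by $R$. The set $B^\circ$ is invariant under reparametrization. By Proposition \ref{structure}, those of its finitely many components which contain nonconstant arcs are null systems. This proves the last assertion. If moreover $GG(X,V)=X$, one of these systems is dominant.
\end{proof}

\subsection{Null systems and Demailly--Semple jets}

To apply the theorem we need to produce sections on a system from forms on birational models.

\begin{lemma}\label{nonnull}
Let $Z$ be a system, $\psi$ a rational map from $Z$ to a projective manifold $Y$, and $Q\ne0$ a rational section of $A^{-1}$ on $Z$. Suppose that, for every affine open $U\subset Y$ meeting the image of $\psi$, each $x_iQ$ is integral over the subring of $\C(Z)$ generated by the $\psi^*u$ and $D\psi^*u$ with $u\in\cO_Y(U)$. Then $Z$ is not null.
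\end{lemma}

\begin{proof}
Embed $Y$ in a projective space and write $\psi=[G_0:\dots:G_{N'}]$, with $G_p$ nonzero sections of a power of $A$ on $Z$. Choose a nonzero section $h$ of a power of $A$ on $Z$ which is divisible by all the $G_p$ and makes $hQ$ regular.

We first show that
\begin{equation}\label{tame}
|Q|(f)\le1\quad\text{if }f\in Z(K),\ T(f)=0,\ h(f)\ne0.
\end{equation}
In a frame at the centre, regular sections take values in $K^\circ[[t]]$ along $f$. So the $G_p(f)(t)$ are analytic on $|t|<1$, and $q=(x_iQ)(f)(t)$ is meromorphic there. For each $p$, the function $q$ satisfies a monic equation whose coefficients are complex polynomials in the $G_{p'}/G_p$ and their first derivatives. Choosing $G_p$ of least order at a given point shows that $q$ has no pole. Choosing $G_p$ of largest norm $\|\cdot\|_r$ gives $\|q\|_r\le r^{-m}$, with $m$ independent of $r$. Hence $|q(0)|\le1$, which proves (\ref{tame}).

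Next, $hQ^n$ is integral over $\cO_Z(U_i)$ for all $n\geq1$ and $i$, in the frame $x_i$. Otherwise some valuation $v$ of $\C(Z)$, of arbitrary rank, is nonnegative on $\cO_Z(U_i)$ and negative at $hQ^n$. Then
$$
0<-v(Q)\le v(h)<-n\,v(Q).
$$
Let $\Gamma_1$ be the smallest convex subgroup of the value group containing $v(h)$, and $\Gamma_0$ the largest one not containing it. Send $P\in\cO_Z(U_i)$ to the class of $v(P)$ in $\Gamma_1/\Gamma_0\subset\mathbb R$, or to $\infty$ if $v(P)\notin\Gamma_1$. This real semivaluation defines an arc with $T(f)=0$, $h(f)\ne0$ and $|Q|(f)>1$, contrary to (\ref{tame}).

Fix $n$ so large that $Q_1=hQ^n$ has values in a negative power of $A$. If $d$ bounds the degrees of its integral equations on the $U_i$, then $h^{nd}Q_1^j$ is regular for every $j$. For large $j$ it is a nonzero section of a negative power of $A$ on $Z$. Multiplying by a power of a suitable $x_i$ gives a nonzero section of $A^{-1}$.
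\end{proof}

Let $P_k(V)$ be the Demailly--Semple tower \cite{Dem97}, and $f_{[k]}$ the lifting of an arc $f$. For a system $Z$, let $Z_k\subset P_k(V)$ be the closure of the set of points $f_{[k]}(0)$ with $f\in Z$ regular.

\begin{proposition}\label{semple}
A system $Z$ is null if and only if $\cO_{P_k(V)}(1)|_{Z_k}$ is not big for any $k\ge1$.
\end{proposition}

\begin{proof}
If this bundle is big, Kodaira's lemma gives a nonzero section of $\cO(m)\otimes A^{-1}$ on $Z_k\subset P(T_Y)$, where $Y=P_{k-1}(V)$. Over an affine open subset of $Y$, sections of $\cO(m)$ on $Z_k$ are integral over the homogeneous coordinate ring. So Lemma \ref{nonnull} applies, with $Q$ obtained by evaluating the section on $f'_{[k-1]}(0)$.

Conversely, let $Q\ne0$ be a homogeneous section of $A^{-1}$ on $Z$ of least weight $m$. Then $m\ge1$, and we put $k=m$. A reparametrization tangent to the identity changes $Q$ by terms of lower weight, so $Q$ is invariant, as in \cite{Dem11}.

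Near any point of $P_k(V)$ there is a holomorphic family of germs $f_w$ with $(f_w)_{[k]}(0)=w$ and $(f_w)'_{[k-1]}(0)\ne0$ \cite[\S\S5--6]{Dem97}. For general $w\in Z_k$, the $k$-jet of $f_w$ is that of an arc in $Z$. Evaluating local extensions of $Q$ on the $f_w$ shows that $Q$ defines a holomorphic section of $\cO(m)\otimes A^{-1}$ on $Z_k$.

Finally, some relatively ample line bundle on $P_k(V)$ maps to a positive power $\cO(a)$, isomorphically on regular jets \cite[\S6]{Dem97}. Hence $\cO(a)\otimes A^e$ is big on $Z_k$ for large $e$, and so is $\cO(a+em)$.
\end{proof}

\section{Rational curves and Green--Griffiths locus}

We now give two situations in which bubbling is bounded. Note first that the bubbles of a map tangent to $V$ are tangent to $V$. By specialization, each $\bar f_\xi$ has the same degrees as a complex map $\mathbb P^1\to X$ tangent to $V$.

\begin{proof}[Proof of Corollary \ref{norat}]
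Let $M$ be the big line bundle, and write $M^e=A\otimes\cO(R)$ with $R$ effective. Then $d_A\le-d_R$. By (\ref{jensen}), bubbling is bounded by $R$, and Theorem \ref{main} applies.
\end{proof}

On a surface, the configuration of rational curves need not be contractible. We use the Riemann--Hurwitz formula instead. The count below is a non-archimedean counterpart of Ahlfors' covering estimate, which is combined with Jensen's formula in a similar way in \cite{GHX26}.

\begin{proposition}\label{surfbub}
Let $S$ be a surface of general type with finitely many rational curves, and let $x$ be a point lying on none of them. Then bubbling on $S$ is bounded by a divisor which does not contain $x$.
\end{proposition}

\begin{proof}
Blowing up points on rational curves, we obtain $\mu\colon S'\to S$ such that the union $G$ of all rational curves of $S'$ has simple normal crossings. The curves contracted by the map to the canonical model are rational. So we can write $eK_{S'}\sim\mu^*A+E$, with $E$ effective and not containing the point over $x$. Choose an effective $R\not\ni x$ with $\mu^*R\ge eG+E$.

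Let $f$ be a map from the closed unit disc to $S$ with $f(0)\notin R$, and lift it to $S'$. We claim that
\begin{equation}\label{count}
d_{K_{S'}+G}(\rho)\le n_G(\rho).
\end{equation}
Given this, (\ref{jensen}) yields
$$
T(f)=\int_0^1(e\,d_{K_{S'}}-d_E)\frac{d\rho}\rho\le-e\log|s_G(f(0))|-\log|s_E(f(0))|,
$$
which proves the proposition.

Let $\xi$ be a bubble in $|t|\le\rho$. Then $\bar f_\xi$ covers a component $C$ of $G$, with some degree $\delta$. If $C$ contains $\nu$ nodes of $G$, then
$$
d_\xi:=\deg\bar f_\xi^*(K_{S'}+G)=\delta(\nu-2).
$$
By Riemann--Hurwitz, these nodes have at least $d_\xi+2$ preimages. At least $d_\xi+1$ of them are residue classes of $\xi$. We call these classes marked.

A marked class which contains no bubble contains a zero of $s_G\circ f$. Indeed, $f$ then maps it to points which specialize to the node. If $z$ is an equation of the other branch of $G$ at the node, then $z\circ f$ is analytic on the class. Its reduction $z\circ\bar f_\xi$ is not identically zero and vanishes at the corresponding point, so $z\circ f$ has a zero.

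Assign to each marked class a maximal bubble inside it or, if there is none, such a zero. This assignment is injective, since $\xi$ is the smallest bubble strictly containing the assigned object. If there are $b$ bubbles in $|t|\le\rho$, we obtain $\sum_\xi(d_\xi+1)\le b+n_G(\rho)$, which is (\ref{count}).
\end{proof}

\section{Green--Griffiths locus of surfaces}

We prove the three parts of Theorem \ref{surfaces} in turn. The results of \cite{GHX26} are not used.

\begin{proof}[Proof of Theorem \ref{surfaces}(1)]
Suppose that $GG(S)\ne S$, so that there is no dominant null system. For a rational or elliptic curve $C$, let $J_C$ be the closure of the set of arcs coming from its normalization. This is a null system, since the normalization has no nonzero negative jet differential.

The closure of the union of all the $J_C$ has $D$-stable ideal, hence finitely many components. Each component is the closure of the union of the $J_C$ it contains, so it is a null system. None is dominant. Therefore $S$ has finitely many rational and elliptic curves.

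Let $x$ be the origin of a regular arc in $B$, and suppose that $x$ lies on no rational curve. By Proposition \ref{surfbub} and Theorem \ref{main}, the arc lies in a null system $Z$, and $\pi(Z)$ is a curve through $x$. Let $Y$ be its normalization. If $Y$ had genus at least two, a nonzero section of $K_Y^m\otimes A^{-1}$ would contradict Lemma \ref{nonnull}. So $GG(S)$ lies in the union of the rational and elliptic curves. This union lies in $\Exc(S)\subset GG(S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surfaces}(2)]
Given $(Y,\cF,g)$, let $Z$ be the closure of the set of projections of arcs in the leaves. It is a dominant system. If it is not null, Proposition \ref{semple} gives a nonzero section of $\cO(m)\otimes A^{-1}$ on some $Z_k$. After a modification of $Y$, lifting the leaves defines a surjective morphism $Y\to Z_k$. The differential of the induced morphism $Y\to P_{k-1}(T_S)$ is bounded and maps $T_\cF$ into $\cO(-1)$, nontrivially. So the section pulls back to a nonzero bounded section of $K_\cF^m\otimes g^*A^{-1}$. If there is no such section, $Z$ is null and $GG(S)=S$.

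Conversely, suppose that $GG(S)=S$. The proof of (1) used only the absence of dominant null systems, so there is such a system $Z$. We have $Z\ne J$, because $S$ carries nonzero negative jet differentials \cite{GG80,Dem11}.

Choose a transcendence basis $u,w$ of $\C(S)$ with $Du\ne0$ on $Z$, and put $\partial=D/Du$. The functions
$$
u,\ w,\ \partial w,\ \partial^2w,\dots\qquad\text{and}\qquad Du,\ D^2u,\dots
$$
are \'etale coordinates on an open subset of $J$ meeting $Z$. Reparametrizations fix the first family and act transitively on the values of the second. Hence the first family is algebraically dependent on $Z$. Take a relation of least order $k$, and of least degree in $\partial^kw$. Differentiating it shows that the subfield $\C(S)(\partial w,\dots,\partial^kw)$ of $\C(Z)$ is stable under $\partial$.

Let $Y$ be a smooth projective model of this field with a morphism $g$ to $S$, and let $\cF$ be the foliation defined by $\partial$. A bounded section of $K_\cF^m$ is integral over the algebra generated by the restrictions of regular $1$-forms, by the analytic characterization of integral closure. So, by Lemma \ref{nonnull}, a nonzero bounded section of $K_\cF^m\otimes g^*A^{-1}$ on any model would show that $Z$ is not null.
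\end{proof}

For the last part we compare bounded sections with arbitrary ones. Repeated blowing up for this purpose is an idea of McQuillan \cite{McQ98}.

\begin{lemma}\label{blowup}
Let $\cF$ be a foliation with reduced singularities on a smooth projective surface $Y$, with $K_\cF$ big, and let $H$ be a line bundle. Then $K_\cF^m\otimes H^{-1}$ has a nonzero bounded section on some modification of $Y$, for some $m\ge1$.
\end{lemma}

\begin{proof}
At each singular point choose formal coordinates $x,y$ whose axes are the two formal separatrices. Let $\mu$ bound the Milnor numbers. Blowing up such a point replaces $K_\cF$ by its pull-back. It produces two reduced singular points, at the origins of the two standard charts, with Milnor numbers at most $\mu$ \cite{Bru04}.

Blow up all singular points $n$ times in succession. At a resulting singular point $p$, the valuation $\operatorname{ord}_p$ is at least $n+1$ on one of $x,y$ and at least $1$ on the other. The singular ideal contains $\mathfrak m_p^\mu$. So a section of $K_\cF^m\otimes H^{-1}$ on $Y$ becomes bounded if its Taylor series at the singular points contain no monomial $x^iy^j$ with
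$$
\min\bigl((n+1)i+j,\ i+(n+1)j\bigr)<\mu m.
$$
This imposes at most $\mu^2m^2/(n+1)+O(m)$ linear conditions at each singular point of $Y$. Since $h^0(K_\cF^m\otimes H^{-1})$ grows like $m^2$, it suffices to take $m\gg n\gg0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surfaces}(3)]
We use the classification of foliated surfaces \cite{Bru04,McQ08}. It says that a reduced foliation on a surface of general type has non-big canonical bundle if and only if it is birational to an isotrivial fibration or to a Hilbert modular foliation.

Suppose that $GG(S)=S$. A nonzero negative symmetric differential vanishes on the null system $Z$ above, so $\partial w$ is algebraic over $\C(S)$. Thus $Y$ is a surface, of general type. By Seidenberg's theorem we may assume that $\cF$ is reduced. Lemma \ref{blowup} shows that $K_\cF$ is not big. Since an isotrivial fibration is rationally dominated by a product of curves, $S$ is dominated as asserted.

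Conversely, let $g\colon Y\to S$ resolve a dominant map from a product or from a Hilbert modular surface, and let $\cF$ be one of its two natural foliations. A nonzero bounded section of $K_\cF^m\otimes g^*A^{-1}$ on some model remains bounded on a higher, reduced model. Since $g^*A$ is big, this would make $K_\cF$ big there, which is false. So (2) applies.
\end{proof}

\begin{remark}
Lemmas \ref{blowup} and \ref{nonnull} show that the system of leaves of a surface foliation with canonical singularities and big canonical bundle is not null. This answers positively the first part of the question of McQuillan recorded in \cite{DR15}, if jet differentials along a singular foliation are understood as sections on that system.
\end{remark}

\section{Base locus on quotients of bounded symmetric domains}

Here the cotangent bundle is nef, and we can work at a fixed order. We use the Jordan triple product $\{x,y,z\}$ of $\Omega$. It is symmetric and bilinear in $x,z$ and antilinear in $y$. Write $x\mathbin{\square}y$ for the operator $z\mapsto\{x,y,z\}$. Its adjoint for the Bergman metric at $0$ is $y\mathbin{\square}x$.

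The quantity $\beta(a,b)=\langle\{b,b,a\},a\rangle$ is a positive multiple of $\|[a,\bar b]\|^2$, hence of minus the bisectional curvature \cite{Mok89}. As $a\mathbin{\square}b$ is a multiple of the action of $[a,\bar b]$, we have
\begin{equation}\label{curv}
\|a\mathbin{\square}b\|^2\le C\beta(a,b).
\end{equation}
For $w\in\Omega$, an automorphism sending $w$ to $0$ is given by
\begin{equation}\label{mobius}
w+x\longmapsto(1-y\mathbin{\square}w)^{-1}y,\qquad y=\mathbf B_w^{-1/2}x,
\end{equation}
where $\mathbf B_wx=x-2\{w,w,x\}+\{w,\{w,x,w\},w\}$ \cite{Kau83}.

Given a $k$-jet of $\Omega$, move its origin to $0$, write it as $\gamma=\sum_{j=1}^ka_jt^j$, and put
$$
\Phi=\|\gamma\|^2=\sum_j\|a_j\|^2.
$$
The stabilizer of $0$ is linear and unitary. So $\Phi$ descends to a smooth function on the jet bundle $J_kT_X$, with compact sublevel sets.

\begin{proof}[Proof of Theorem \ref{bsd}]
Suppose that $\beta(a_j,b)=0$ for all $j$, and normalize $b\in\partial\Omega$. By (\ref{curv}), $a_j\mathbin{\square}b=b\mathbin{\square}a_j=0$. So (\ref{mobius}) sends the jet $sb+\gamma$ to $\gamma$ for every $|s|<1$, and these jets project into a compact subset of $J_kT_X$.

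Let $p$ be the expression on $\Omega$ of a jet differential of order $k$ with values in $K_X^{-1}$, and let $\kappa$ be the Bergman kernel on the diagonal. Then $|p(sb+\gamma)|^2\kappa(sb)$ is bounded. Since $\kappa(sb)\to\infty$ as $|s|\to1$, the maximum principle gives $p(\gamma)=0$. The base locus does not depend on the ample bundle, so the condition is sufficient.

For the converse we compute the Levi form of $\Phi$ at $\gamma$. A tangent vector is a pair $(b,c)$, with $b\in\C^n$ and $c$ a $k$-jet without constant term. By (\ref{mobius}), the jet $sb+\gamma+sc$ is moved to
$$
\gamma+sc+\bar s\{\gamma,b,\gamma\}+|s|^2\bigl(\{b,b,\gamma\}+2\{\gamma,b,c\}\bigr)+\bar s^2(\cdots)+O(|s|^3),
$$
with products taken modulo $t^{k+1}$. The Levi form is therefore
$$
\|c\|^2+\|\{\gamma,b,\gamma\}\|^2+2\sum_j\beta(a_j,b)+4\operatorname{Re}\langle\{\gamma,b,c\},\gamma\rangle.
$$
By (\ref{curv}), the last term is at most $C'\|\gamma\|\,\|c\|\bigl(\sum_j\beta(a_j,b)\bigr)^{1/2}$ in absolute value. For small $\varepsilon$, the Levi form on $\{\Phi=\varepsilon\}$ is thus at least
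\begin{equation}\label{levi}
\tfrac12\|c\|^2+\sum_j\beta(a_j,b).
\end{equation}

Let $h$ be the function on nonzero jets which equals $1$ on $\{\Phi=\varepsilon\}$ and is multiplied by $|\lambda|$ under $t\mapsto\lambda t$. It is a smooth metric on the dual of the tautological orbifold line bundle $L$ of $(J_kT_X\setminus0)/\C^*$. The complex tangent space of $\{\Phi=\varepsilon\}$ is complementary to the $\C^*$-orbit, and on it $i\partial\bar\partial\log h$ is a positive multiple of the Levi form of $\Phi$. By (\ref{levi}), $L$ has semipositive curvature. The curvature is positive at every jet $[\gamma]$ for which no $b$ as in the statement exists.

Hence $L$ is nef, and $L^{\dim W}\cdot W>0$ for every positive-dimensional subvariety $W$ through such a $[\gamma]$. The augmented base locus of a nef $\mathbb Q$-line bundle on a projective variety is the union of the positive-dimensional subvarieties on which it is not big \cite{Nak00,Bir17}. So some section of $L^m\otimes A^{-1}$ is nonzero at $[\gamma]$. This section is a negative jet differential of order $k$.
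\end{proof}

\section{Final remarks on the Green--Griffiths--Lang conjecture}\label{final}

One can try to prove the degeneracy of entire curves in stages. One cuts the jet space by a jet differential, finds a new one on each dominant component of the zero set, and repeats. This is the method of Lu and Yau \cite{LY90} and of Demailly \cite{Dem15}. Diverio and Rousseau discuss it as a less demanding substitute for $GG(X)\ne X$.

By Theorem \ref{main} and Proposition \ref{semple}, it is not less demanding when bubbling is bounded, nor on any surface of general type. In these cases, if the method succeeds, then global jet differentials of sufficiently high order already give $GG(X)\ne X$. Our proof gives no bound on that order, because Proposition \ref{key} rests on compactness.

Three points remain open. First, we do not know whether (b) can be dropped from Theorem \ref{main} in general. We have dropped it for surfaces of general type and under the hypothesis of Corollary \ref{norat}. Second, in higher dimension we do not know whether a dominant null system always yields a vanishing of tensors, as in (\ref{DR}), along a distribution on a dominating variety. Third, we do not know whether $Y$ can always be taken to be a surface in Theorem \ref{surfaces}(2). If so, the classification in (3) would hold for all surfaces of general type.

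\end{document}
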